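\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[margin=30mm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Pm}{\mathbb P}
\newcommand{\Ev}{\mathbb E}
\newcommand{\Rs}{\mathscr R}
\newcommand{\D}{\mathcal D}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Isl}{\mathsf I}
\newcommand{\B}{\overline B}
\newcommand{\eps}{\varepsilon}
\newcommand{\vphi}{\varphi}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\len}{len}

\begin{document}
\title[The depinning transition of planar forced curvature flow]{Continuity and power-law bounds at the depinning transition of planar forced curvature flow}
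\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a curve driven by curvature and a constant force $F$ through Poisson obstacles in the plane, at and near the critical force $F_c$. We prove that the depinning transition is continuous: the effective speed $v(F)$ tends to zero as $F\downarrow F_c$. For steep impenetrable obstacles we obtain
$c(F-F_c)^{\gamma}\le v(F)\le C(F-F_c)^{\alpha}$
with $0<\alpha\le\gamma<\infty$. For sparse obstacles with any Lipschitz radial profile, the same holds at almost every point of the critical curve, and a logarithmic upper bound holds at every point. At $F_c$ itself, bounded sets are pinned, with a polynomial tail bound, and every front needs time $R^{1+\alpha}$ to advance by $R$.

The main step is a Russo--Seymour--Welsh theorem for stationary barriers. Two barriers that cross can be joined for free only by turning in one direction. We prove that the opposite turn costs a constant factor in probability, with no change of the force or of the obstacle density.
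\end{abstract}

\maketitle
{\small\textbf{MSC2020 subject classification:} 60K35, 53E10, 35B27, 35R60, 82B43}
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A dislocation line or a magnetic domain wall in an impure material does not move on large scales until the applied force exceeds a threshold $F_c$. Physicists describe this depinning as a continuous phase transition: a correlation length should diverge at $F_c$, and the mean speed should grow from zero like a power of $F-F_c$ \cite{Kar98}.

We consider the basic geometric model of this phenomenon. The boundary of a set in $\R^2$ moves with outward normal velocity
\begin{equation}\label{eq:flow}
V=-\kappa+f(x),\qquad f(x):=F-\sup_{X\in\omega}\vphi(|x-X|).
\end{equation}
Here $\kappa$ is the curvature, positive for discs, $\omega$ is a Poisson point process of intensity $\rho$, and the obstacle profile $\vphi\ge0$ is Lipschitz and vanishes on $[1,\infty)$.

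Interfaces are pinned for small $F$ \cite{DDS11} and ballistic for $F\ge C\sqrt\rho$ \cite{CDO22}. Fischer and Ingmanns \cite{FI26a,FI26b} proved that for small $\rho$ and almost every $F\ge C\sqrt\rho$ the motion homogenizes to a motion with constant speed. Their theory starts from a positive effective minimum speed, so it does not reach the transition. In particular, it leaves open whether the speed tends to zero at the threshold or jumps there, and what happens at the threshold itself. We answer these questions.

\subsection{An application of the main result: impenetrable obstacles}
At small force, a single obstacle is impenetrable if $r\vphi(r)>1$ for some $r$. An example covered by the next theorem is $\vphi(r)=K(1-r)_+$ with $K>4$.

\begin{theorem}\label{thm:intro}
Suppose that $r\mapsto r\vphi(r)$ is unimodal with maximum larger than $1$, and let $0<\rho\le\rho_0(\vphi)$. There are $F_c>0$ and $\alpha,\gamma,c,C>0$ such that the following holds almost surely for each fixed $F$.
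\begin{itemize}
\item If $F\le F_c$, the evolution of every compact set stays bounded.
\item If $F>F_c$, the evolution of every sufficiently large disc, rescaled by $1/t$, converges to a disc of deterministic radius $v(F)$.
\end{itemize}
Moreover,
\[
c\,(F-F_c)^{\gamma}\le v(F)\le C\,(F-F_c)^{\alpha}\qquad\text{for }0<F-F_c\le c .
\]
\end{theorem}

\subsection{Set evolutions and arrival times}
We use the level-set evolution, as in \cite{FI26a}. For a closed set $S$, let $u$ be the viscosity solution of
\begin{equation}\label{eq:ls}
\partial_tu-|\nabla u|\operatorname{div}\frac{\nabla u}{|\nabla u|}+f|\nabla u|=0,\qquad u(\cdot,0)=\min\{1,\dist(\cdot,S)\}.
\end{equation}
Put $\Rs_t(S):=\{u(\cdot,t)=0\}$ and $\Rs_\infty(S):=\bigcup_{t\ge0}\Rs_t(S)$. The \emph{critical force} is
\[
F_c=F_c(\rho):=\inf\big\{F\ge0:\ \Pm[\Rs_\infty(S)\text{ is unbounded for some compact }S]>0\big\}.
\]
We measure the fastest possible propagation by the arrival time
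\[
m(x,R):=\inf\big\{t\ge0:\ \Rs_t(\R^2\setminus B_R(x))\cap\B_1(x)\ne\emptyset\big\}.
\]
By comparison, no set at distance $R$ from $x$ reaches $\B_1(x)$ before time $m(x,R)$. Lower bounds on $m$ therefore apply to flat and concave fronts, and to the tips of thin fingers.

\subsection{The informal main result}
For sparse obstacles of any profile we find three regimes. Below $F_c$, every front stops within a distance that is polynomial in $(F_c-F)^{-1}$. At $F_c$, the medium contains regions of every size which no front can enter, and these force all fronts to be polynomially sub-ballistic. Above $F_c$, the speed is positive and tends to zero as $F\downarrow F_c$. The precise statements are Theorems~\ref{thm:crit} and~\ref{thm:near}.

We do not prove that the velocity exponent exists, only that its upper and lower values are positive and finite. For general profiles, the power-law upper bound may fail on a null set of critical forces, where we prove a logarithmic bound. Our arguments use planarity and isotropy.

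\subsection{Structure of the paper}
Section~\ref{s:lit} reviews earlier work. Section~\ref{s:set} contains the assumptions and definitions, Section~\ref{s:main} the main results and the strategy, and Section~\ref{s:pre} basic facts, which are proved in Appendix~\ref{s:app}. The gluing lemma and the Russo--Seymour--Welsh (RSW) theorem are proved in Sections~\ref{s:glue} and~\ref{s:rsw}. Sections~\ref{s:ball} and~\ref{s:sharp} lead to the lower bound on the speed. Section~\ref{s:slow} gives the upper bounds and concludes.

\section{Related literature}\label{s:lit}

\subsection{Physical motivation}
The scaling theory of depinning is mostly formulated for graphs, through the quenched Edwards--Wilkinson equation \cite{Kar98}. In isotropic planar media, simulations show that overhangs matter at the threshold \cite{KFR23}. Grassberger \cite{Gra18} conjectures that critically pinned interfaces in such media belong to the universality class of ordinary percolation. A velocity exponent near a percolation threshold is studied numerically in \cite{KHPA98}. Our proof follows this percolation picture.

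\subsection{Periodic environments}
Dirr and Yip \cite{DY06} proved a square-root law for the speed of a semilinear graph model in a periodic medium, under a non-degeneracy condition. There the transition is a bifurcation in one periodicity cell, and no length scale diverges.

\subsection{Homogenization in random environments}
Armstrong and Cardaliaguet \cite{AC18} homogenized forced mean curvature flow under a coercivity condition, and Feldman \cite{Fel19} treated positive forcing in the plane. The closest work is that of Fischer and Ingmanns. In \cite{FI26a} they allow impenetrable obstacles, assuming an effective minimum speed on large scales. In \cite{FI26b} they derive this assumption in the plane from a box criterion. We borrow their use of non-shrinking sets and their observation that holes behind the front can be filled in. We do not use their homogenization theorem.

\subsection{Pinning and depinning in random environments}
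Dirr, Dondl and Scheutzow \cite{DDS11} showed that the pinning threshold $F_*$ is positive. Courte, Dondl and Ortiz \cite{CDO22} showed that $F_*$ and the ballistic threshold $F^*$ are both of order $\sqrt\rho$. Bodineau and Teixeira \cite{BT15} deduced ballistic motion of discrete graphs from the rarity of blocking surfaces, and proved $F_*=F^*$ for a planar lattice model. Section~\ref{s:ball} is a counterpart of their criterion for \eqref{eq:flow}. Equality of the two thresholds also comes out of our proof. By itself it says nothing about a jump of the speed or about the critical force.

\subsection{Related results from percolation}
The gluing lemma is inspired by those of Duminil-Copin, Sidoravicius and Tassion \cite{DST16} and of Newman, Tassion and Wu \cite{NTW17} for slabs. They modify a configuration locally and recover the place of modification from a minimal path. They isolate the modification by closing edges. We have no such operation, because a barrier depends on every obstacle that it grazes.

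We also use Kesten's finite-size correlation length \cite{Kes87}, the decision-tree method for sharp thresholds \cite{OSSS05,DRT19}, the comparison of derivatives of Aizenman and Grimmett \cite{AG91}, and the tortuosity argument of Aizenman and Burchard \cite{AB99}.

\section{Setting and assumptions}\label{s:set}

\subsection{Assumptions on the obstacles}
Let $L\ge1$ be a Lipschitz constant of $\vphi\not\equiv0$. We always assume:
\begin{itemize}
\item[(A)] \textbf{The obstacles push back at the threshold.} There holds $F_c<\max\vphi$.
\end{itemize}
Some statements use a stronger condition:
\begin{itemize}
\item[(S)] \textbf{Steep impenetrable obstacles.} There is $r_*\in(0,1)$ such that $\vphi(r_*)>F_c+1/r_*$ and $r\vphi(r)$ is nonincreasing on $[r_*,1]$.
\end{itemize}
By Lemma~\ref{lem:pin}, $F_c(\rho)\to0$ as $\rho\to0$. At small intensity, therefore, (A) holds for every profile and (S) holds for the profiles of Theorem~\ref{thm:intro}.

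Fix $F_1\in(F_c,\max\vphi)$ and an integer $r_0\ge1$ with $F_1+2/r_0<\max\vphi$. Constants $c,C>0$ depend only on $\vphi$ and $\rho$ unless stated otherwise. In Sections~\ref{s:glue} and~\ref{s:rsw} they are uniform over forces in $[0,F_1]$ and intensities in $[\rho,2\rho]$. We write $\Pm_F$ or $\Pm_{F,\rho}$ to display the parameters.

\subsection{Shelters}
An open set $W$ with $C^2$ boundary \emph{touches} a closed set $P$ at $x$ if $x\in P\cap\partial W$ and $W\cap P$ is empty near $x$. Its curvature is denoted by $\kappa_W$.

\begin{definition}
A closed set $P$ is a \emph{shelter} if $\kappa_W(x)\ge f(x)$ whenever $W$ touches $P$ at $x$. The \emph{island event} $\Isl(x,\ell,\ell')$ is the event that there is a shelter $P$ with $\B_\ell(x)\subset P\subset\B_{\ell'}(x)$. We omit $x$ if $x=0$.
\end{definition}

Fronts cannot enter shelters. The island event increases with $\omega$, decreases with $F$, and depends only on the obstacles $X$ with $\ell-1\le|X-x|\le\ell'+1$. We also need a time-dependent version.

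\begin{definition}
A nonincreasing family $(P_t)_{t\ge t_0}$, closed in space-time, is \emph{retreating} in an open set $O$ if the following holds. Let $t>t_0$ and let $(W_s)$ be a smooth family such that $W_t$ touches $P_t$ at $x\in O$, and $W_s\cap P_s$ is empty near $x$ for $s\le t$ close to $t$. Then the outward normal velocity of $W_s$ at $(x,t)$ is at least $f(x)-\kappa_{W_t}(x)$.
\end{definition}

\subsection{Barriers}
For $F\le F_1$ define the open set of \emph{core points}
\[
\D=\D(\omega):=\{x:\ f<-1/r_0\text{ on }\B_{r_0}(x)\}.
\]
Tile the plane by square \emph{cells} of side $(2Lr_0)^{-1}$. By the choice of $r_0$,
\begin{equation}\label{eq:core}
x\in\D\quad\text{if every cell meeting $\B_{r_0+1}(x)$ contains an obstacle.}
\end{equation}

\begin{definition}
A \emph{barrier} is an oriented simple arc, made of finitely many circular arcs and segments, with the following properties at each of its points $x\notin\D$. The one-sided curvatures, counted positive for left turns, exceed $f(x)$. If $x$ is not an endpoint, the angle on the left side is at most $\pi$.
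\end{definition}

A barrier blocks a front coming from its left. It may always turn left, and inside $\D$ it may turn in any way. Subarcs of barriers are barriers, and a barrier remains one when obstacles are added. The condition at $x$ depends only on $\omega\cap\B_{r_0+1}(x)$. The law of the set of barriers is invariant under translations, rotations, and reflections combined with reversal of the orientation.

Barriers are described by finitely many real parameters, so the events below are universally measurable and measurable selections exist.

\section{Main results and the strategy for the proof}\label{s:main}

\subsection{The main results}

\begin{theorem}[Main result at the critical force]\label{thm:crit}
Assume \textup{(A)}. Then $F_c>0$, and there is $\alpha>0$ such that the following holds at $F=F_c$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\Pm[\Isl(\ell,2\ell)]\ge c$ for all $\ell\ge C$. Under \textup{(S)}, also $\Pm[\Isl(\ell,2\ell)]\le1-c$.
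\item $\Pm[\Rs_\infty(\B_r)\not\subset B_R]\le C(r/R)^\alpha$ for $1\le r\le R$.
\item $\Pm[m(x,R)\le cR^{1+\alpha}]\le C\exp(-c\sqrt R)$ for $R\ge1$.
\end{enumerate}
\end{theorem}

By (c), under the scaling $\eps\Rs_{t/\eps}(\eps^{-1}S)$ a critical front advances locally by $O(\eps^{\alpha/(1+\alpha)})$ in bounded time. Thus the forward front homogenizes at $F_c$, with speed zero and at an algebraic rate.

\begin{theorem}[Main result near the critical force]\label{thm:near}
Assume \textup{(A)}. For every $F>F_c$ there is $v(F)>0$ such that, almost surely, $t^{-1}\Rs_t(S)\to\B_{v(F)}$ in Hausdorff distance for every compact $S$ containing a sufficiently large disc around the origin. There are $\alpha,\gamma>0$ such that the following holds for $0<\delta\le c$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item At $F=F_c-\delta$ there holds $\Pm[m(x,R)<\infty]\le C\exp(-c\delta^\gamma R)$.
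\item There holds $c\delta^\gamma\le v(F_c+\delta)\le C|\log\delta|^{-\alpha}$.
\item There is a Lebesgue null set $\mathcal N$, depending only on $\vphi$, such that
\[
v(F_c+\delta)\le C\delta^{\alpha}\qquad\text{if \textup{(S)} holds or if }F_c\notin\mathcal N .
\]
\end{enumerate}
The upper bounds apply to all fronts. If $w$ denotes the upper bound in \textup{(b)} or \textup{(c)}, then at $F=F_c+\delta$ the probability $\Pm[m(x,R)\le R/w]$ decays exponentially in $R$.
\end{theorem}

The function $F_c(\rho)$ is continuous wherever (A) holds, see Remark~\ref{rem:cont}. The critical forces therefore fill an interval, and (c) applies to almost all of them for every profile.

\subsection{Overall strategy for the proof}
We define a correlation length $\xi(F)$ as the first scale at which long barriers are unlikely.

\subsubsection{Islands below the correlation length}
A barrier with free ends gives little control on the speed, since a front can pass its ends and peel it off. We need closed barriers that protect their interior. These run clockwise, so they need right turns. At a crossing of two barriers only the left turn yields a barrier.

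A cluster of obstacles at the crossing would allow a right turn. We cannot create such clusters by raising the intensity, because we need the result at $F_c$. Instead we insert at most two clusters and show that their location can be recovered from the new configuration. This leads to islands with probability at least $c$ at all scales below $\xi$.

\subsubsection{The lower bound on the speed}
An expanding front that barely moves during a unit of time is close to a barrier for a slightly smaller force. Hence, if $\xi(F)<\infty$, fronts at force $F+\delta$ have speed at least $c\delta^3/\xi(F)$. A sharp threshold argument for the island event bounds $\xi(F_c+\delta)$ by a power of $1/\delta$.

\subsubsection{The upper bound on the speed}
A front has bounded speed and must go around islands. Each scale with islands lengthens its route by a constant factor. Islands up to scale $\ell$ thus reduce the speed by a power of $\ell$.

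\section{Preliminaries}\label{s:pre}

For compact $S$, let $\widehat S$ be the union of $S$ and the bounded components of its complement. A \emph{chain} is a finite sequence of points with steps of length at most $1$.

\begin{lemma}[Set evolutions]\label{lem:evo}
The evolution is a semigroup and is monotone in $S$ and $f$. Moreover, locally uniformly in $F$:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\Rs_t(S)\subset S+\B_{C(t+\sqrt t)}$. Every point of $\Rs_t(S)$ is joined to $S$ by a chain in $\bigcup_{s\le t}\Rs_s(S)$ with at most $Ct+1$ steps. An increasing evolution of a disc is connected.
\item If $(P_t)$ is retreating in $\R^2$ and $\dist(S,P_0)>0$, then $\Rs_t(S)\cap P_t=\emptyset$.
\item Let $u\ge0$ be a continuous subsolution of \eqref{eq:ls} in $O\times(t_0,\infty)$ whose positivity set is nonincreasing in time. The time slices of $\overline{\{u>0\}}$ are retreating in $O$.
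\item If $S$ is compact, $\Rs_t(S)$ is increasing and $S'\subset\widehat S$, then $\Rs_t(S')\subset\widehat{\Rs_t(S)}$.
\end{enumerate}
\end{lemma}

\begin{lemma}[Shelters]\label{lem:shel}\leavevmode
\begin{enumerate}[label=\textup{(\alph*)}]
\item Finite unions of shelters are shelters. So are Hausdorff limits, also if the forces converge. In particular every closed disc contains a largest shelter.
\item If $P$ is a shelter and $\dist(S,P)>0$, then $\Rs_\infty(S)\cap P=\emptyset$. If $\dist(S,P)>1$ and $\delta\le e^{-2LT}$, the evolution at force $F+\delta$ avoids $P$ up to time $T$.
\end{enumerate}
\end{lemma}

A \emph{crosscut} of a polygonal Jordan domain $Q$ is a simple arc that lies in $Q$ except for its endpoints, which lie on $\partial Q$.

\begin{lemma}[Barriers]\label{lem:bar}\leavevmode
\begin{enumerate}[label=\textup{(\alph*)}]
\item Take finitely many barrier crosscuts of $Q$, and let $V$ be a component of the intersection of their open left sides. Then $V$ is a Jordan domain. Every crosscut in $\partial V$, oriented with $V$ on its left, is a barrier.
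\item Let $P$ be a finite union of closed Jordan domains $P_j$. Suppose that every $x\in\partial P$ lies on some $\partial P_j$ which, oriented clockwise, is a barrier near $x$. Then there is a shelter between $P$ and $P+\B_{r_0}$.
\end{enumerate}
\end{lemma}

\begin{lemma}[Peierls estimate]\label{lem:pei}
There is a universal $\eps_0>0$ with the following property. Declare the sites of $\ell\Z^2$ good according to the translates of an event which depends only on $\omega\cap B_{100\ell}$ and has probability at least $1-\eps_0$. Fix a site $z$ and $n\ge1$. With probability at least $1-e^{-n}$, every sequence of at least $n$ distinct sites, starting at $z$ and with steps of length at most $30\ell$, has at least half of its sites good.
\end{lemma}

We take $\eps_0$ so small that the usual consequences of the Peierls argument also hold. The good sites have a unique infinite cluster, and the diameters of finite clusters have exponential tails. Except with probability $Ce^{-cn}$, this cluster crosses a given rectangle of fixed shape and size $n\ell$, and two given sites of it at distance at most $n\ell$ have graph distance at most $Cn$.

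\begin{lemma}[A criterion for pinning]\label{lem:pin}
If $\Pm_F[\Isl(\ell,3\ell)]\ge1-\eps_0$ for some $\ell\ge2$, then
\[
\Pm_F[m(x,R)<\infty]\le Ce^{-cR/\ell}\qquad\text{and}\qquad F\le F_c.
\]
Furthermore $F_c>0$, and $F_c(\rho)\to0$ as $\rho\to0$.
\end{lemma}

\begin{definition}[Correlation length]
Fix an integer $\ell_1\ge\max\{10^5r_0,1/F_c\}$ and put $\ell_0:=2\ell_1$. For $F\le F_1$ let $\xi(F)\in[\ell_1,\infty]$ be the least integer $\ell\ge\ell_1$ with
\[
\Pm_F[B_{20\ell}\text{ contains a barrier of diameter at least }\ell]<\eps_0 .
\]
\end{definition}

\section{Gluing barriers by a right turn}\label{s:glue}

Let $0\le F\le F_1$. Let $Q$ be a polygonal Jordan domain such that
\begin{equation}\label{eq:qc}
\begin{gathered}
\text{any $x,y\in\overline Q$ are joined by a polygonal path of length at most $\tfrac32|x-y|$}\\
\text{which lies in $Q$ except possibly for its endpoints.}
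\end{gathered}
\end{equation}
Rectangles and L-shaped domains qualify. Let $J_0,J_1,J$ be disjoint closed arcs of $\partial Q$, with $J$ on the right side of the crosscuts from $J_0$ to $J_1$. Fix a Borel set $Q'\subset\overline Q$.

Let $\Cc(\omega)$ be the set of barrier crosscuts from $J_0$ to $J_1$ that lie in $Q'$. For $\Gamma\in\Cc(\omega)$, let $U(\Gamma)$ be the closure of its left side. If $\Cc(\omega)\neq\emptyset$, put
\[
I(\omega):=\bigcap_{\Gamma\in\Cc(\omega)}U(\Gamma).
\]
This set is disjoint from $J$, contains the arc of $\partial Q$ between $J_0$ and $J_1$ on the left, and decreases when obstacles are added. By Lemma~\ref{lem:bar}(a), the intersection of two sets $U(\Gamma)$ contains a third one. Therefore
\begin{equation}\label{eq:dir}
\text{every compact set disjoint from $I$ is disjoint from some $U(\Gamma)$.}
\end{equation}
An \emph{arm} is a barrier which ends on $J$ and otherwise lies in $Q$. A single point of $J$ also counts as an arm.

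\begin{proposition}[Gluing lemma]\label{prop:glue}
Let $\tilde\omega$ be an independent copy of $\omega$, and let
\[
p:=\Pm\big[\Cc(\omega)\ne\emptyset\text{ and some arm for $\tilde\omega$ starts in }I(\omega)+B_1\big].
\]
Then a barrier crosscut of $Q$ from $J_0$ to $J$ exists with probability at least $cp$. The constant does not depend on $Q,Q',J_0,J_1,J$.
\end{proposition}

We would like to insert obstacles where the shortest arm reaches $I$. However, this arm may rely on similar clusters that are already present near $I$. The new configuration would then have many preimages. To avoid this, we label some clusters near $I$ by auxiliary random flags. We stop the arm at the first labelled cluster and extend that cluster.

\begin{proof}
Put $r:=2r_0+10$ and $R:=100r$.

\smallskip\noindent\underline{Step 1: Passing to one configuration.}
Let $A$ be the event that $\Cc(\omega)\neq\emptyset$ and some arm for $\omega$ starts within distance $r-1$ of $I(\omega)$. We show that $\Pm[A]\ge p$.

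Let $Z(\omega):=\{z\in\Z^2:\dist(z,I)\le2\}$, so that $I+B_1\subset Z(\omega)+B_1$. For fixed $Z$, the event $\{\Cc\ne\emptyset,\ Z(\omega)=Z\}$ depends only on the obstacles in $Z+\B_{r_0+2}$. Indeed, \eqref{eq:dir} gives $\Gamma$ with $U(\Gamma)\subset I+B_1$. Changing the other obstacles does not change the elements of $\Cc$ that lie in $U(\Gamma)$, and these elements determine $I$.

The event that some arm starts in $Z+\B_{2r_0+4}$ depends only on the obstacles outside $Z+\B_{r_0+2}$, since an arm can be cut at its last visit to $Z+\B_{2r_0+4}$. The two events are thus independent, and together they imply $A$. Summing over $Z$ gives $\Pm[A]\ge p$.

\smallskip\noindent\underline{Step 2: Flags.}
Let $\Lambda$ be a maximal $1$-separated subset of $Q$, with a fixed total order. A \emph{flag} is a quadruple $\theta=(z,n,x,y)$ with $z\in\Lambda$, an integer \emph{size} $n\ge1$, and \emph{ends} $x,y\in\Lambda\cap\B_n(z)$. Its \emph{discs} are $\B_R(x)$ and $\B_R(y)$, and its \emph{territory} is $\B_{n+R}(z)$.

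Raise each flag with probability $e^{-n}$, independently of each other and of $\omega$. Almost surely, finitely many flags are raised. A raised flag is \emph{active} if
\begin{enumerate}[label=(\roman*)]
\item one of its discs meets $I$,
\item $\B_{R-r}(x)\cup\B_{R-r}(y)\subset\D$,
\item $x$ and $y$ are joined by a path in $\D\cap Q\cap\B_n(z)$.
\end{enumerate}
Let $I^+$ be the union of $I$ and the discs of all active flags, and put $Y:=\{y\in\Lambda:\dist(y,I^+)\le r\}$. Let $\len(y)$ be the infimum of the lengths of the arms starting in $\B_1(y)$. On $A$, this is finite for some $y\in Y$. Let $y^*$ minimize $(\len(y),y)$ lexicographically over $Y$. Then
\begin{equation}\label{eq:avoid}
\text{if $\len(y^*)>0$, every arm from $\B_1(y^*)$ shorter than $\len(y^*)+\tfrac12$ avoids $I^+$.}
\end{equation}
Otherwise, delete the arm up to a point of $I^+$, and then one more unit of length, or all but the endpoint if less remains. The result is an arm shorter than $\len(y^*)$ which starts within distance $1$ of $Y$. This contradicts minimality.

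If $\len(y^*)=0$, then $\B_1(y^*)$ contains a point of $J$. In both cases there is an arm $\beta$ from $\B_1(y^*)$ which avoids $I$.

\smallskip\noindent\underline{Step 3: The modification.}
On $A$ we define a flag $\theta^*$ with ends $x^*,y^*$. If $\dist(y^*,I)\le r$, put $x^*:=y^*$ and $\theta^*:=(y^*,2R,y^*,y^*)$.

Otherwise $y^*$ is within distance $R+r$ of an end $e$ of an active flag $\theta=(z,n,x,y)$. Some end $e'$ of $\theta$ satisfies $\B_R(e')\cap I\ne\emptyset$. Choose $x^*\in\Lambda$ within distance $1$ of this intersection, and put
\[
\theta^*:=(e,2R,x^*,y^*)\quad\text{if }e=e',\qquad\qquad
\theta^*:=(z,n+2R,x^*,y^*)\quad\text{if }e\ne e'.
\]
All choices are made by fixed rules. In every case $\dist(x^*,I)\le r$.

Let $\mathcal T$ be the set of flags whose territory meets a disc of $\theta^*$. Lower all flags in $\mathcal T$, and then raise $\theta^*$. Add obstacles to every empty cell that meets $\B_{R-r+r_0+1}(x^*)\cup\B_{R-r+r_0+1}(y^*)$, and call the result $\omega'$. Outside the discs of $\theta^*$, this changes neither $f$ nor $\D$.

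We check that $\theta^*$ is active in the new configuration. Property (ii) follows from \eqref{eq:core}. Property (iii) is trivial in the first case. In the other cases, join $x^*$ to $e'$ and $e$ to $y^*$ by \eqref{eq:qc}. Both paths have length at most $\frac32(R+r)<2(R-r)$, so they lie in $\D(\omega')$ by (ii) for $\theta$ and $\theta^*$. If $e\neq e'$, connect them by the path of $\theta$. Finally, suppose that (i) fails. By \eqref{eq:dir}, some $\Gamma\in\Cc(\omega')$ has $U(\Gamma)$ disjoint from both discs. Then $\Gamma\in\Cc(\omega)$, which contradicts $\dist(x^*,I(\omega))\le r$.

Next, $\omega'$ has a barrier crosscut from $J_0$ to $J$. By \eqref{eq:dir}, choose $\Gamma\in\Cc(\omega)$ with $U(\Gamma)\cap\beta=\emptyset$. By (ii), (iii) and \eqref{eq:qc}, a polygonal path in $\D(\omega')$ leads from the open left side of $\Gamma$, through $x^*$ and $y^*$, to the starting point of $\beta$. It lies in $Q$ except possibly for its endpoint. It contains a simple arc from $\Gamma$ to $\beta$ that meets them only at its ends. Follow $\Gamma$, then this arc, then $\beta$. The resulting crosscut is simple and its new part lies in $\D(\omega')$, so it is a barrier.

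\smallskip\noindent\underline{Step 4: The new configuration determines $\theta^*$.}
Suppose that two configurations of obstacles and flags, with indices $1$ and $2$, have the same image, and that $\theta_1^*\ne\theta_2^*$.

The flag $\theta_2^*$ is raised after modification $1$. Hence it was raised before, and its territory avoids the discs of $\theta_1^*$. Its properties (ii) and (iii) therefore hold already for $\omega_1$. So does (i), because $I(\omega')\subset I(\omega_1)$. Thus $\theta_2^*$ is active in configuration $1$. Likewise $\theta_1^*$ is active in configuration $2$, so that $y_1^*\in Y_2$.

If $\len_1(y_1^*)>0$, then by \eqref{eq:avoid} the almost shortest arms for $\omega_1$ from $\B_1(y_1^*)$ avoid the discs of $\theta_2^*$. They are barriers for $\omega'$, and hence for $\omega_2$. It follows that $\len_2(y_1^*)\le\len_1(y_1^*)$. This also holds if $\len_1(y_1^*)=0$, by using a one-point arm. Therefore
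\[
(\len_2(y_2^*),y_2^*)\le(\len_2(y_1^*),y_1^*)\le(\len_1(y_1^*),y_1^*).
\]
By symmetry $y_1^*=y_2^*$. This is impossible, since the territory of $\theta_2^*$ avoids the discs of $\theta_1^*$.

\smallskip\noindent\underline{Step 5: Counting.}
For each cell, sample a Poisson process conditioned to be nonempty, and an independent Bernoulli variable which decides whether these points are present. Condition on the former. Adding obstacles now means switching on at most $C$ Bernoulli variables, and the modification is a map on a countable probability space.

Fix an image. By Step 4 it determines $\theta^*$, of size $n^*$ say, and hence $\mathcal T$. Its preimages agree with it except in $C$ known cells and in the flags of $\mathcal T$. The set $\mathcal T$ contains at most $Cn^6$ flags of size $n$. So the state of $\mathcal T$ in the image has probability at least $ce^{-n^*}$.

The states of $\mathcal T$ that occur in preimages have total probability at most $Ce^{-n^*}$. This is trivial if $n^*=2R$. Otherwise every preimage has a raised flag of size $n^*-2R$, with the same centre as $\theta^*$ and with ends within distance $2R$ of $x^*$ and $y^*$. There are at most $C$ such flags.

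Hence the preimages have total probability at most $C$ times that of the image. Summing over the images and using Step 1 completes the proof.
\end{proof}

\section{Islands at all scales below the correlation length}\label{s:rsw}

\begin{theorem}[RSW theorem]\label{thm:rsw}
If $0\le F\le F_1$ and $\ell_0\le\ell\le\xi(F)$, then $\Pm_F[\Isl(\ell,2\ell)]\ge c$.
\end{theorem}

\begin{proof}
Put $\ell':=\lfloor\ell/2\rfloor$, $w:=\ell'/4$, $H:=20\ell'$ and $\sigma:=w/1000$. Let $\pi(s)$ be the probability that a rectangle with sides $s$ and $4s$ has a barrier crosscut from a given short side to the other one. By isotropy, it does not depend on the position of the rectangle. In Steps 1--3 we show that
\begin{equation}\label{eq:hard}
\pi(s)\ge c\qquad\text{for some }s\in[\sigma,w].
\end{equation}

\smallskip\noindent\underline{Step 1: Three cases.}
Since $\ell_1\le\ell'<\xi(F)$, the disc $B_H$ contains a barrier of diameter at least $\ell'$ with probability at least $\eps_0$. Such a barrier crosses one of boundedly many horizontal or vertical strips of width $w$. Let
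\[
Q:=(0,w)\times(-3H,H),\qquad Q':=[0,w]\times(-H,H).
\]
By symmetry and a union bound, there are intervals $J_0,J_1$ of length $\sigma/100$ on the left and right sides of $Q'$ with $\Pm[\Cc\ne\emptyset]\ge c$. On this event use \eqref{eq:dir} to select $\Gamma(\omega)\in\Cc(\omega)$ with $\Gamma(\omega)\subset I(\omega)+B_1$. Let $h$ be the height of its starting point. One of the following cases has probability at least $c$.
\begin{enumerate}[label=(\arabic*)]
\item $\Gamma$ contains two points on a vertical line at distance at least $\sigma$.
\item For some $j$, the first point of $\Gamma$ on the line $x_1=j\sigma$ satisfies $|x_2-h|\ge\sigma$.
\item Neither holds.
\end{enumerate}

In case (3), all points of $\Gamma$ on the lines $x_1=j\sigma$ satisfy $|x_2-h|<2\sigma$. If $|x_2-h|<10\sigma$ along all of $\Gamma$, then $\Gamma$ crosses lengthwise a fixed rectangle with sides $w/4$ and $w$. Otherwise a subarc passes from $|x_2-h|=2\sigma$ to $|x_2-h|=10\sigma$ strictly between two consecutive lines. It crosses lengthwise one of boundedly many rectangles with sides $\sigma$ and $4\sigma$. Either way we obtain \eqref{eq:hard}.

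\smallskip\noindent\underline{Step 2: Oblique crossings in cases (1) and (2).}
We claim that there are $w'\in[\sigma,w]$ and two intervals of length $\sigma/100$, on the lines $x_1=0$ and $x_1=w'$, with two properties. The heights of their centres differ by some $a\ge\sigma/6$. With probability at least $c$, a barrier crosscut of $(0,w')\times(-3H,H)$ leads from the first to the second.

In case (2) this follows from a union bound. Consider case (1). Let $\Gamma$ contain $q$ and $q+be_2$, where $\sigma\le b\le2H$. Let $\tilde\Gamma$ be any crosscut in $Q'$ from $J_0$ to $J_1$, and let $t\in[b/3,2b/3]$. Then
\begin{equation}\label{eq:chord}
\tilde\Gamma-te_2\text{ meets }\Gamma\qquad\text{or}\qquad\Gamma-(b-t)e_2\text{ meets }\tilde\Gamma .
\end{equation}
Indeed, in each pair the endpoints of the shifted curve are below those of the other curve. If the first pair is disjoint, then $q$ lies above $\tilde\Gamma-te_2$ in the strip $0\le x_1\le w$. So the point $q+te_2$ of $\Gamma-(b-t)e_2$ lies above $\tilde\Gamma$, and the second pair meets.

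Apply \eqref{eq:chord} to $\Gamma(\omega)$ and $\Gamma(\tilde\omega)$. Integrating in $t$ and using exchangeability, we get
\[
\int_{\sigma/3}^{2H}\Pm\big[\Gamma(\tilde\omega)-te_2\text{ meets }\Gamma(\omega)\big]\,dt\ge c\sigma .
\]
The integrand is therefore at least $c$ for some $t$. As $\tilde\omega-te_2$ is again an independent copy of $\omega$, Proposition~\ref{prop:glue} applies with $J=J_1-te_2$. So $J_0$ is joined to $J_1-te_2$ with probability at least $c$. One of the intervals $J_1$ and $J_1-te_2$ differs in height from $J_0$ by at least $\sigma/6$. This proves the claim.

\smallskip\noindent\underline{Step 3: From oblique crossings to \eqref{eq:hard}.}
We name intervals of length $\sigma/100$ by their centres. By reflection and translation, the rectangle $(0,w')\times(-CH,CH)$ has a barrier crosscut from $(0,0)$ to $(w',-a)$ with probability at least $c$. The same holds from $(w',0)$ to $(0,-a)$.

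Let $\Cc$ consist of the crosscuts of the first kind. Those of the second kind start in $I$, so Proposition~\ref{prop:glue} applies. With probability at least $c$ there is a barrier crosscut from $(0,0)$ to $(0,-a)$. We call it an arch. It is oriented clockwise, and its base is the segment between its endpoints.

By Harris' inequality, with probability at least $c$ such arches exist for all translations by $-jae_2/2$ with $0\le j\le20w'/a$. Their bases overlap. Apply Lemma~\ref{lem:bar}(a) in a rectangle of width $w'$ containing all of them, with $V$ the component adjacent to the side $x_1=w'$. The boundary of $V$ avoids the interior of every base. It thus contains a barrier crosscut from the highest endpoint to the lowest one. A subarc crosses $(0,w')\times(-5w',-w')$ lengthwise, which gives \eqref{eq:hard} with $s=w'$.

\smallskip\noindent\underline{Step 4: From \eqref{eq:hard} to islands.}
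Apply Proposition~\ref{prop:glue} with
\begin{gather*}
Q=(0,4s)^2\setminus[0,3s]^2,\qquad Q'=[0,4s]\times[3s,4s],\\
J_0=\{0\}\times[3s,4s],\qquad J_1=\{4s\}\times[3s,4s],\qquad J=[3s,4s]\times\{0\}.
\end{gather*}
A downward crosscut of $(3s,4s)\times(0,4s)$ starts in $I$, so $p\ge\pi(s)^2$. With probability at least $c$ we obtain a barrier in $Q$ from $J_0$ to $J$. Together with two segments of the axes, it bounds a closed Jordan domain $P_0$ with $[0,3s]^2\subset P_0\subset[0,4s]^2$.

By isotropy and Harris' inequality, with probability at least $c$ there are such domains $P_0,\dots,P_7$ for all rotations by multiples of $\pi/4$. The two segments in $\partial P_j$ have length at most $4s<3\sqrt2s$, and they run along diagonals of the squares contained in $P_{j\pm1}$. They therefore lie in the interior of $\bigcup_jP_j$. Since $4\sqrt2s+r_0\le6s$, Lemma~\ref{lem:bar}(b) gives $\Pm[\Isl(3s,6s)]\ge c$.

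Finally, cover $\B_\ell$ by boundedly many discs of radius $3s$ with centres in $\B_\ell$. As $6s\le\ell$, Harris' inequality and Lemma~\ref{lem:shel}(a) yield the theorem.
\end{proof}

\begin{corollary}\label{cor:arm}
Suppose that $\Pm[\Isl(\ell,2\ell)]\ge c$ for $\ell_0\le\ell\le R$. Then, for some $\alpha\in(0,1)$,
\[
\Pm[\Isl(\ell,2\ell)\text{ fails for all }\ell\in[\ell_0,R]]\le CR^{-\alpha},\qquad
\Pm[\Rs_\infty(\B_r)\not\subset B_R]\le C(r/R)^\alpha\quad(r\ge1).
\]
\end{corollary}

\begin{proof}
The island events for $\ell=4^j\ell_0$ are independent, which gives the first bound. By Harris' inequality, with probability at least $c$ the events $\Isl(y,\ell,2\ell)$ occur for $100$ equally spaced points $y\in\partial B_{10\ell}$. A chain avoiding these shelters cannot cross the circle. If $r<8\ell$, Lemmas~\ref{lem:evo}(a) and~\ref{lem:shel}(b) then give $\Rs_\infty(\B_r)\subset B_{10\ell}$. These events are also independent for $\ell=4^j\ell_0$.
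\end{proof}

\section{The effective speed for finite correlation length}\label{s:ball}

In this section $0\le F'\le F_1$, $\xi:=\xi(F')<\infty$ and $0<\delta\le1$. The evolution has force $F\ge F'+\delta$, and we assume $2\xi F>1$. The last condition holds whenever $F>F_c/2$. The arguments are valid at any intensity.

Put $\eta:=\delta/(10L)$. A site $z\in\xi\Z^2$ is \emph{clear} if $B_{20\xi}(z)$ contains no barrier for the force $F'$ of diameter at least $\xi$. Lemma~\ref{lem:pei} applies to clear sites. For a retreating family we write
\[
V_t:=\{x:\dist(x,P_t)>2\eta\}.
\]

\subsection{Crossing a clear region}

\begin{lemma}\label{lem:local}
Let $z$ be clear and let $(P_t)_{t\ge t_0}$ be retreating in $B_{20\xi}(z)$. Suppose that $V_{t_0}$ contains a continuum $K\subset B_{10\xi}(z)$ of diameter at least $\xi$. Then, for $T:=C\xi^2\delta^{-3}$, the set $V_{t_0+T}$ contains a Jordan curve in $B_{5\xi}(z)\setminus\B_{3\xi}(z)$ that surrounds $z$.
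\end{lemma}

\begin{proof}
Take $z=0$.

\smallskip\noindent\underline{Step 1: An almost stationary set.}
The integral of $\min\{1,\dist(\cdot,P_t)\}$ over $B_{20\xi}$ is nondecreasing in $t$. It grows by $c\eta^3$ between $t$ and $t+1$ unless
\begin{equation}\label{eq:slow}
P_t\cap B_{19\xi}\subset P_{t+1}+B_\eta .
\end{equation}
So \eqref{eq:slow} holds for some $t=t_1\in[t_0,t_0+T-1]$. Define the closed set
\[
P:=\bigcup_{t_1\le t\le t_1+1}\big(P_t+\B_{\eta(t-t_1)}\big).
\]
Let $W$ touch $P$ at $x\in B_{19\xi}$, with inner normal $\nu$. By \eqref{eq:slow}, the points of $P_{t_1}\cap B_{19\xi}$ are interior to $P$. Hence $x=y+\eta(t-t_1)\nu$ for some $t>t_1$ and $y\in P_t$. The sets $W-\eta(s-t_1)\nu$ avoid $P_s$ near $y$ and have normal velocity $\eta$ at $(y,t)$. Therefore
\begin{equation}\label{eq:touch}
\kappa_W(x)\ge f(y)-\eta\ge f(x)-(L+1)\eta .
\end{equation}
The set $P':=P+\B_\eta$ is disjoint from $K$, and its complement lies in $V_{t_1+1}$.

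\smallskip\noindent\underline{Step 2: Covering $\partial P'$ by circular caps.}
Let $q\in\partial P'\cap\B_{18\xi}$, and let $y\in P$ be nearest to $q$. Choose coordinates with $y=0$ and $q=\eta e_2$. Put $k:=f(y)-(L+2)\eta$. Let the graph of $h$ be the arc of curvature $k$ with $h(0)=h'(0)=0$. Since $P$ avoids $B_\eta(q)$, the points of $P$ with $|x_1|<\eta$ and $x_2\le\eta$ satisfy $x_2\le x_1^2/\eta$.

We claim that there are $p^\pm\in P$, arbitrarily close to $0$, with $\pm p_1^\pm>0$ and $p_2^\pm>h(p_1^\pm)$. Suppose that there is no such $p^+$ near $0$. Choose successively small $s_0,\lambda,s_1>0$, and maximize
\[
\psi(x):=x_2-h(x_1)-\tfrac\eta4x_1^2+\lambda x_1
\]
over $P\cap([-s_1,s_0]\times[-\eta,\eta])$. On the right edge we have $\psi\le-\frac\eta4s_0^2+\lambda s_0<0$. On the left edge we have $\psi\le O(s_1^2)-\lambda s_1<0$. On the bottom edge $\psi<0$, and the top edge does not meet $P$. As $\psi(0)=0$, the maximum is attained at an interior point close to $0$. There the set $\{\psi>\max\psi\}$ touches $P$ with curvature close to $k+\eta/2$. This contradicts \eqref{eq:touch}. The argument for $p^-$ is symmetric.

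For small $\mu>0$ consider the cap
\[
\{p_1^-<x_1<p_1^+,\quad \eta/2<x_2<\eta+h(x_1)+\mu\}.
\]
It contains $q$. Its closed vertical sides lie in $B_\eta(p^\pm)$ and its bottom lies in $B_\eta(0)$, so all three lie in the interior of $P'$. Its top is an arc of curvature $k$, and $k>f-\delta$ along this arc. We choose $p^\pm$ and $\mu$ so small that the closed cap avoids $K$.

\smallskip\noindent\underline{Step 3: Conclusion.}
Cover $\partial P'\cap\B_{18\xi}$ by finitely many caps. Increase the numbers $\mu$ slightly, so that the top arcs meet transversally and no three meet at a point. Let $G$ be the complement of the union of $P'$ and the closed caps. Then $K\subset G\subset V_{t_0+T}$.

Inside $B_{18\xi}$, the boundary of $G$ consists of disjoint simple curves made of top arcs, and $G$ is convex at their corners. Their subarcs are barriers for $F'$. Since $0$ is clear, the curves meeting $\B_{16\xi}$ are closed and have diameter less than $\xi$.

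The set $K$ is not enclosed by any of these curves. Any two points of $B_{14\xi}$ outside all of them can be joined without meeting $\partial G$, by following a segment and going around the curves. So all such points belong to $G$. Following $\partial B_{4\xi}$ in the same way gives the required Jordan curve.
\end{proof}

\subsection{Existence of the speed}

\begin{proposition}\label{prop:shape}
There is $v(F)\ge c\delta^3/\xi$ such that, almost surely, $t^{-1}\Rs_t(S)\to\B_{v(F)}$ for every compact $S$ containing a sufficiently large disc around the origin.
\end{proposition}

\begin{proof}
Let $\mathcal K$ be the infinite cluster of clear sites. A \emph{seed} is a site $z\in\mathcal K$ with $\omega\cap B_{3\xi}(z)=\emptyset$. Since $2\xi F>1$, the disc $D_z:=\B_{2\xi}(z)$ initially expands. By the semigroup property, its evolution is increasing. Apply Lemma~\ref{lem:local} along a path in $\mathcal K$ to the family from Lemma~\ref{lem:evo}(c). With $d$ the graph distance in $\mathcal K$, this gives
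\begin{equation}\label{eq:path}
\B_{3\xi}(z')\subset\widehat{\Rs_t(D_z)}\qquad\text{for }z'\in\mathcal K\text{ and }t\ge T(1+d(z,z')).
\end{equation}

\smallskip\noindent\underline{Step 1: Subadditivity.}
Let $x^*$ be the seed nearest to $x$, with ties broken lexicographically. The distance $|x-x^*|$ has all moments. To see this, take sites at spacing $\sqrt n$ in $B_n(x)$. By Harris' inequality, each is vacant in the above sense and connected by clear sites to distance $\sqrt n/10$ with probability bounded below. These events are independent for large $n$, and finite clusters of that size are exponentially unlikely.

Define
\[
\tau(x,y):=\inf\big\{t:\ D_{y^*}\subset\widehat{\Rs_t(D_{x^*})}\big\}.
\]
By Lemma~\ref{lem:evo}(d), $\tau$ satisfies the triangle inequality. By \eqref{eq:path}, the probability of $\tau(x,y)>CTn/\xi$ decays faster than any power of $n$, uniformly for $|x-y|\le n$.

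Kingman's theorem gives deterministic limits of $\tau(0,nx)/n$ for $x\in\xi\Z^2$. As in \cite{CD81}, the tail bound and the Borel--Cantelli lemma make the convergence uniform in the direction. Almost surely,
\[
\tau(0,x)=\mu(x)+o(|x|),
\]
where $\mu$ is convex, positively homogeneous and at most $CT|x|/\xi$. By Lemma~\ref{lem:evo}(a), $\mu(x)>0$ for $x\ne0$.

\smallskip\noindent\underline{Step 2: Thin fingers are not faster.}
Write $S_t:=\Rs_t(D_{0^*})$, with level-set function $u$. We claim that, almost surely, $x\in S_t$ implies $\tau(0,x)\le t+o(|x|)$.

Put $n:=|x|^{1/4}$ and use coordinates centred at $x$. As $S_t$ is connected, it contains a continuum $K\subset[-n,n]^2$ from the centre to a side, say the top. In $O:=(-3n,3n)\times(0,n)$, this continuum separates $\{x_1<-n\}$ from $\{x_1>n\}$. Let $O'$ be the component of $O\setminus K$ containing the latter set.

Since $u$ vanishes on $K$ after time $t$, the function $u\mathbf 1_{O'}$ is a continuous subsolution in $O\times(t,\infty)$. Its retreating family is empty in $\{x_1<-n\}$ and agrees with that of $u$ in $\{x_1>n\}$.

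Almost surely, for all large $|x|$, a path in $\mathcal K\cap O$ leads from $\{x_1<-2n\}$ to $\{x_1>2n\}$ at distance more than $20\xi$ from $\partial O$. It has $O(n^2)$ sites. Apply Lemma~\ref{lem:local} along it to the family of $u\mathbf 1_{O'}$. At the last site, the resulting Jordan curve lies in the set $V$ belonging to $u$. Continue with the family of $u$ along a path of length $O(n)$ to $x^*$. The total time is $O(n^2)$, which proves the claim.

\smallskip\noindent\underline{Step 3: The shape.}
By Step 2, $\widehat{S_t}\subset\{\mu\le t+o(t)\}$. Conversely, fix $\eps>0$ and let $\eps t\le\mu(x)\le(1-\eps)t$. At some time $s=\mu(x)+o(t)$ the set $\widehat{S_s}$ contains $x^*$ but not $(1+\eps)x$. The segment between these points meets $S_s\subset S_t$. Hence $t^{-1}S_t\to\{\mu\le1\}$.

Let $S\supset D_{0^*}$ be compact. A circuit of $\mathcal K$ surrounds $S$, so \eqref{eq:path} gives $S\subset\widehat{S_{t_0}}$ for some $t_0$. By Lemma~\ref{lem:evo}(d), $S_t\subset\Rs_t(S)\subset\widehat{S_{t+t_0}}$, and the limit is the same. Since it is deterministic and is the limit for all large discs, isotropy shows that it is a disc. Its radius is at least $\xi/(CT)$.
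\end{proof}

\begin{corollary}\label{cor:inf}
There holds $\xi(F)=\infty$ for $0\le F<F_c$, and $\Pm_{F_c}[\Isl(\ell,2\ell)]\ge c$ for all $\ell\ge\ell_0$.
\end{corollary}

\begin{proof}
If $\xi(F)<\infty$ for some $F<F_c$, Proposition~\ref{prop:shape} gives unbounded growth at forces slightly below $F_c$, which is impossible. So Theorem~\ref{thm:rsw} applies at all scales, with a constant independent of $F<F_c$. The island events decrease as $F\uparrow F_c$. By Lemma~\ref{lem:shel}(a), their intersection is the island event at $F_c$.
\end{proof}

\section{A polynomial bound for the correlation length}\label{s:sharp}

\begin{proposition}\label{prop:sharp}
There are $C,\gamma_0>0$ such that the following holds for $0<\delta\le\min\{1,F\}$, $F\le F_1$ and $\ell_\delta:=C\delta^{-\gamma_0}$. If $\xi(F)\ge\ell_\delta$, then
\[
\Pm_{F-\delta}[\Isl(\ell_\delta,3\ell_\delta)]>1-\eps_0 .
\]
\end{proposition}

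We use the two-function inequality of O'Donnell, Saks, Schramm and Servedio \cite[Section~3]{OSSS05}. Let $E',E$ be events on a finite product of probability spaces. Suppose that an algorithm decides $E'$ and reveals the coordinate $q$ with probability $\operatorname{rev}(q)$. Then
\begin{equation}\label{eq:osss}
\Pm[E'\cap E]-\Pm[E']\Pm[E]\le\sum_q\operatorname{rev}(q)\operatorname{Inf}_q(E),
\end{equation}
where $\operatorname{Inf}_q(E)$ is the probability that resampling $q$ changes $\mathbf 1_E$.

Our coordinates are the restrictions of $\omega$ to unit squares. For a local increasing event, the Poincar\'e inequality and the Margulis--Russo formula for Poisson processes \cite{LP17} give
\begin{equation}\label{eq:russo}
\sum_q\operatorname{Inf}_q(E)\le2\rho\int\Pm[\omega\notin E,\ \omega\cup\{x\}\in E]\,dx=2\rho\,\partial_\rho\Pm[E].
\end{equation}

\begin{proof}
Let $C\le\ell\le\xi(F)$ and $E:=\Isl(\ell,3\ell)$. We use \eqref{eq:flow} also for obstacle sets that are not discrete.

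\smallskip\noindent\underline{Step 1: Increasing the intensity.}
Work at an intensity $\rho'\in[\rho,2\rho]$. For $k\in[2\ell,3\ell]$ let $P_k$ be the largest shelter in $\B_k$. It determines the event $E_k:=\Isl(\ell,k)\subset E$, which has probability at least $c$ by Theorem~\ref{thm:rsw}.

The following algorithm finds $P_k$. Treat every point of every unrevealed square as an obstacle, and let $\tilde P\supset P_k$ be the largest shelter in $\B_k$ for this obstacle set. If an unrevealed square is within distance $1$ of $\partial\tilde P$, reveal it and repeat. When the algorithm stops, the forcing has its true value on $\partial\tilde P$. So $\tilde P$ is a true shelter and equals $P_k$.

A square with centre $x$ is not revealed if $|x|>k+2$. Nor is it revealed if $\Isl(x,\ell',2\ell')$ occurs for some $\ell'\in[\ell_0,(k-|x|)/2]$, since then $\B_{\ell_0}(x)\subset P_k$. By Corollary~\ref{cor:arm}, it is revealed with probability at most $C(1+|k-|x||)^{-\alpha}$. Average \eqref{eq:osss} over $k$ and use \eqref{eq:russo} to get
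\[
\partial_{\rho'}\Pm_{F,\rho'}[E]\ge c\ell^\alpha\big(1-\Pm_{F,\rho'}[E]\big).
\]
Hence
\begin{equation}\label{eq:thr}
\Pm_{F,\rho+\eps}[E]\ge1-\exp(-c\eps\ell^\alpha)\qquad\text{for }0\le\eps\le\rho .
\end{equation}

\smallskip\noindent\underline{Step 2: Trading intensity for force.}
Put $\eta:=\delta/L$. Take independent Poisson processes of \emph{plain} and \emph{fat} centres, with intensities $a$ and $b$, where $\rho\le a+b\le2\rho$. Let $\omega$ consist of the plain centres and the discs $\B_\eta(X)$ around the fat centres. Let $\Pi(a,b)$ be the probability of $E$ at force $F$. Then $\Pi(0,\rho)\le\Pm_{F-\delta,\rho}[E]$. Define
\[
A:=\{y:\omega\notin E,\ \omega\cup\{y\}\in E\},\qquad
A':=\{y:\omega\cup\{y\}\notin E,\ \omega\cup\B_\eta(y)\in E\}.
\]
We have $\partial_a\Pi=\Ev|A|$ and $\partial_b\Pi-\partial_a\Pi=\Ev|A'|$. By the Mecke formula, the expected number of plain centres in $A'$ is $a\Ev|A'|$.

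Let $x\in A$, and suppose that some centre $X$ is within distance $\log\ell$ of $x$. If $\B_\eta(X)$ meets $A$, then $X$ is plain and belongs to $A'$. Otherwise the segment from $X$ to $x$ contains a point at distance $\eta/2$ from $A$. The open disc of radius $\eta/2$ around this point lies in $A'$. Integrating over $x\in\B_{3\ell+1}$, we find
\[
\Ev|A|\le C\delta^{-2}(\log\ell)^2\,\Ev|A'|+C\ell^2e^{-\pi\rho(\log\ell)^2}.
\]
Let $\eps:=c\delta^2/(\log\ell)^2$ with $c$ small. Along the path $(a,b)=((1-s)(\rho+\eps),s\rho)$, $0\le s\le1$, the derivative of $\Pi$ is $\rho\Ev|A'|-\eps\Ev|A|\ge-1/\ell$. With \eqref{eq:thr}, this gives
\[
\Pm_{F-\delta,\rho}[E]\ge1-\exp\big(-c\delta^2\ell^\alpha/(\log\ell)^2\big)-1/\ell .
\]
The proposition follows with $\gamma_0=3/\alpha$.
\end{proof}

Proposition~\ref{prop:sharp} and Lemma~\ref{lem:pin} imply, for small $\delta>0$,
\begin{equation}\label{eq:xi}
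\xi(F_c+2\delta)<\ell_\delta .
\end{equation}

\begin{remark}\label{rem:cont}
For $F$ slightly above $F_c$ we have $\xi(F)<\infty$. For $F<F_c$, Corollary~\ref{cor:inf} and Proposition~\ref{prop:sharp} give $\Pm[\Isl(\ell,3\ell)]>1-\eps_0$ for some $\ell$. Both conditions are strict inequalities for a local event, so they persist under small changes of $\rho$. By Proposition~\ref{prop:shape} and Lemma~\ref{lem:pin}, $F_c$ is continuous at $\rho$.
\end{remark}

\section{Slowdown by islands and the proof of the main results}\label{s:slow}

\subsection{Lower bounds for arrival times}

\begin{proposition}\label{prop:slow}
For every $c_1>0$ there are $\alpha\in(0,1)$ and $c,C>0$ with the following property. Let $R\ge C$ and $0\le F\le F_1$, and suppose that
\[
\Pm_F[\Isl(\ell,3\ell)]\ge c_1\qquad\text{for }\ell_0\le\ell\le\sqrt R .
\]
Then, for the evolution with any force in $[F,F+e^{-2LR^2}]$,
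\begin{align}
\Pm[m(x,2R)\le R^{1+\alpha}]&\le Ce^{-c\sqrt R},\label{eq:s1}\\
\Pm[m(x,R')<R'R^\alpha/10]&\le Ce^{-cR'/R}\qquad\text{for all }R'\ge10R.\label{eq:s2}
\end{align}
\end{proposition}

\begin{proof}
Steps 1 and 2 adapt the argument of \cite{AB99}.

\smallskip\noindent\underline{Step 1: Islands block all segments.}
We choose a large $M$, put $\zeta:=1/(10M^2)$, and then choose a large $K\ge M\ell_0$. Let $s_k:=K^k$ and $a_k:=s_k/M$, and let $n$ satisfy $s_n\le\sqrt R<s_{n+1}$.

For $1\le k\le n$, call $z\in\frac{s_k}4\Z^2$ \emph{$k$-good} if every segment of length $s_k/2$ in $B_{3s_k}(z)$ passes within distance $a_k/2$ of a point $y$ at which $\Isl(y,a_k,3a_k)$ occurs at force $F$. Up to an error $a_k/2$ there are at most $CM^4$ such segments. Each carries $cM$ points with independent island events. So $z$ fails to be $k$-good with probability at most $CM^4(1-c_1)^{cM}$. We fix $M$ so that this is at most $\eps_0$.

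Let $G(x)$ be the following event. For each $1\le k\le n$, every sequence of at least $R/(2s_k)$ distinct sites of $\frac{s_k}4\Z^2$ in $B_{3R/2}(x)$, with steps at most $2s_k$, has at least half of its sites $k$-good. Here we centre the lattices at $x$. The event depends only on $\omega\cap B_{2R}(x)$, and Lemma~\ref{lem:pei} gives $\Pm[G(x)]\ge1-Ce^{-c\sqrt R}$.

\smallskip\noindent\underline{Step 2: Chains avoiding the islands are long.}
We show that
\begin{equation}\label{eq:G}
\text{on $G(x)$, the evolution of $\R^2\setminus B_{2R}(x)$ avoids $\B_{R/10}(x)$ up to time $R^{1+\alpha}$.}
\end{equation}
This implies \eqref{eq:s1}. Suppose that it meets this disc at a time $t\le R^2$. By Lemma~\ref{lem:evo}(a) there is a chain with $N_0\le Ct+1$ steps, starting in $\B_{R/10}(x)$ and stopped on leaving $B_R(x)$. By Lemma~\ref{lem:shel}(b) it avoids all the shelters used in Step 1.

Call this the sequence of level $0$. Given the sequence of level $k-1$, define a subsequence $y_0,\dots,y_{N_k}$ with the same endpoints: $y_{j+1}$ is the last point within distance $s_k$ of $y_j$. Then $N_k-1\ge R/(2s_k)$. All steps but the last have length in $[s_k-s_{k-1},s_k]$. The points $y_0,\dots,y_{N_k-1}$ are more than $s_k/2$ apart, so their nearest sites are distinct.

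Consider a step from $y_j$ to $y_{j+1}$ other than the last. It comprises at least $K-1$ steps of level $k-1$. Suppose that the site nearest to $y_j$ is $k$-good. Then the segment $[y_j,y_{j+1}]$ contains a point $q$ such that $\B_{a_k/2}(q)$ lies in a shelter. Since $s_{k-1}\le a_k/4$, the polygon of level $k-1$ avoids $B_{a_k/4}(q)$. Its length between $y_j$ and $y_{j+1}$ is thus at least
\[
\big(|y_{j+1}-y_j|^2+a_k^2/4\big)^{1/2}\ge(1+\zeta)|y_{j+1}-y_j| .
\]
Such a step comprises at least $(K-1)(1+\zeta)$ steps of level $k-1$. On $G(x)$, and for large $K$ and $R$, we conclude that
\[
N_{k-1}\ge(K-1)(1+\zeta/2)(N_k-1)\ge K(1+\zeta/4)N_k .
\]
Hence $N_0\ge(1+\zeta/4)^nR/2\ge cR^{1+2\alpha}$ with $\alpha:=\log(1+\zeta/4)/(4\log K)$. This gives $t>R^{1+\alpha}$ for large $R$.

\smallskip\noindent\underline{Step 3: Larger distances.}
Call $z\in\frac R{10}\Z^2$ good if $G(z)$ occurs. Let $S:=\R^2\setminus B_{R'}(x)$, and let $t(z)$ be the first time at which $\Rs_t(S)$ meets $\B_{R/10}(z)$.

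Suppose that $t(z)<\infty$ and $\dist(z,S)>2R$. At the first time $t'$ at which the evolution meets $\B_{2R}(z)$, it still avoids the open disc, by Lemma~\ref{lem:evo}(a). So $t(z)>t'$, and $t(z)\ge t'+R^{1+\alpha}$ if $z$ is good, by \eqref{eq:G}. Moreover, some site $z'$ within distance $3R$ of $z$ has $t(z')\le t'$.

Iterate this, starting from the site nearest to $x$. We obtain at least $R'/(5R)$ distinct sites, and each good one contributes $R^{1+\alpha}$ to $m(x,R')$. Lemma~\ref{lem:pei} now gives \eqref{eq:s2}.
\end{proof}

\subsection{Islands above the critical force}

\begin{lemma}\label{lem:above}
There is a null set $\mathcal N=\mathcal N(\vphi)$ with the following property. If \textup{(S)} holds or $F_c\notin\mathcal N$, then for small $\delta>0$
\[
\Pm_{F_c+\delta}[\Isl(\ell,3\ell)]\ge c\qquad\text{for }\ell_0\le\ell\le c\delta^{-1/2}.
\]
\end{lemma}

\begin{proof}
By coupling, a change of the intensity by $C\delta$ changes $\Pm[\Isl(\ell,3\ell)]$ by at most $C\ell^2\delta$.

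Assume (S), and put $\lambda:=F_c/(F_c+\delta)$. Let $P$ be a compact shelter for $\omega$ at force $F_c$. Let $P'$ be the union of $\lambda P$ and the discs $\B_{r_*}(\lambda X)$ with $X\in\omega$ and $\dist(\lambda X,\lambda P)\le1$. We claim that $P'$ is a shelter for $\lambda\omega$ at force $F_c+\delta$.

Let $W$ touch $P'$ at $\lambda x$. If this point lies on one of the discs, then $\kappa_W\ge-1/r_*\ge F_c+\delta-\vphi(r_*)$, as required. Otherwise $x\in P$ and $\lambda|x-X|>r_*$ for all $X\in\omega$. Let $X$ attain the supremum in $f(x)$, and put $r:=|x-X|$. By (S),
\[
\kappa_W\ge\lambda^{-1}\big(F_c-\vphi(r)\big)\ge F_c+\delta-\vphi(\lambda r).
\]
This proves the claim. As $\lambda\omega$ has intensity $\rho/\lambda^2$, we obtain for $\ell\ge2$
\begin{equation}\label{eq:dil}
\Pm_{F_c+\delta}[\Isl(\ell,3\ell)]\ge\Pm_{F_c}[\Isl(\ell/\lambda,2\ell/\lambda)]-C\ell^2\delta .
\end{equation}
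Corollary~\ref{cor:inf} concludes this case.

For a general profile, let $\rho^*(F):=\inf\{\rho':F_c(\rho')\ge F\}$. This function is nondecreasing. Let $\mathcal N$ be the set of forces at which it is finite but has no finite derivative. By Lebesgue's theorem, $\mathcal N$ is a null set.

Let $F_c=F_c(\rho)\notin\mathcal N$. Since $\rho^*(F_c)\le\rho$, the intensity $\rho':=\rho+C\delta$ satisfies $F_c(\rho')\ge F_c+2\delta$ for small $\delta$. By Proposition~\ref{prop:shape}, we have $\xi(F_c+\delta)=\infty$ at intensity $\rho'$. Theorem~\ref{thm:rsw} then gives $\Pm_{F_c+\delta,\rho'}[\Isl(\ell,2\ell)]\ge c$ for all $\ell\ge\ell_0$. It remains to change the intensity back to $\rho$.
\end{proof}

\subsection{Proof of the main results}
We decrease $\alpha$ where necessary.

\begin{proof}[Proof of Theorem~\ref{thm:crit}]
Lemma~\ref{lem:pin} gives $F_c>0$. The lower bound in (a) is Corollary~\ref{cor:inf}. It implies (b) by Corollary~\ref{cor:arm} and (c) by \eqref{eq:s1}.

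Assume (S), and suppose that $\Pm_{F_c}[\Isl(\ell,2\ell)]>1-\eps_0$ for some $\ell\ge\ell_0$. By \eqref{eq:dil} with $\lambda\ell$ in place of $\ell$, the criterion of Lemma~\ref{lem:pin} holds at $F_c+\delta$ for small $\delta>0$. This is impossible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:near}]
By \eqref{eq:xi} and Proposition~\ref{prop:shape}, the speed exists for every $F>F_c$, and $v(F_c+3\delta)\ge c\delta^{3+\gamma_0}$. For (a), apply Proposition~\ref{prop:sharp} at the force $F_c-\delta/2$, where $\xi=\infty$, and then Lemma~\ref{lem:pin}.

For the upper bound in (b), apply \eqref{eq:s2} with $F=F_c$ and $R=(|\log\delta|/2L)^{1/2}$. For (c), apply it with $F=F_c+\delta$ and $R=c/\delta$, which Lemma~\ref{lem:above} allows. This proves the bounds on $m$. By the Borel--Cantelli lemma, applied to $m(x,|x|/2)$ for $x\in\Z^2$, they imply $v(F_c+\delta)\le CR^{-\alpha}$.
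\end{proof}

Theorem~\ref{thm:intro} follows, since (S) holds under its hypotheses.

\appendix
\section{Proofs for the preliminaries}\label{s:app}

\begin{proof}[Proof of Lemma~\ref{lem:evo}]
We use the comparison, stability and invariance theorems for \eqref{eq:ls}, see \cite{Gig06} or the summary in \cite[Appendix~A]{FI26a}. They give monotonicity and the semigroup property. We also use the geometric form of the definition of a subsolution \cite[Section~2.2 and Chapter~5]{Gig06}: a closed nonincreasing family is retreating exactly if its indicator function is a subsolution. Indeed, for test functions with nonzero gradient this is the defining inequality. Tests with vanishing gradient reduce to the sign of the time derivative, which is correct by monotonicity. As usual for parabolic equations, one may test with past times only.

For (a), comparison with a shrinking circular hole gives the inclusion. Iterating it over short time steps gives the chains. For an increasing evolution the chains lie in $\Rs_t(S)$ and their steps can be made arbitrarily short. This gives connectedness.

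For (b), a positive multiple of $\mathbf 1_{P_t}$ is a subsolution which initially lies below $u$. For (c), the indicator of $\overline{\{u>0\}}$ is the upper relaxed limit of the subsolutions $\min\{1,ku\}$.

For (d), which is the hole-filling argument of \cite{FI26a}, let $O:=\R^2\setminus\widehat S$. The solution $u$ for $S$ vanishes on $\partial O$ at all times. The supersolution $1-\mathbf 1_{\Rs_t(S')}$ equals $1$ in $O$ at time $0$. Comparison in $O$ gives $\Rs_t(S')\cap O\subset\Rs_t(S)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:shel}]
A set touching a finite union touches one of its members. For limits, write a touching set as $\{\psi>0\}$ with $\nabla\psi\ne0$. Subtract $|\cdot-x|^4$ from $\psi$, so that its local maximum on $P$ is strict. The maximum points on the approximating sets converge to $x$, and the curvature inequality passes to the limit. This proves (a).

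The constant family $P$ is retreating, so Lemma~\ref{lem:evo}(b) gives the first part of (b). For the second part put $r(t):=e^{-2Lt}$. If a smooth family touches $P+\B_{r(t)}$ at $(x,t)$, its normal velocity is at least $2Lr(t)$. Translating it to the nearest point of $P$ shows that its curvature is at least $f(x)-Lr(t)$. Since $\delta\le Lr(t)$ for $t\le T$, the family $P+\B_{r(t)}$ is retreating for $f+\delta$ up to time $T$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:bar}]
By Ker\'ekj\'art\'o's theorem \cite{Ker23}, every component of a finite intersection of bounded Jordan domains is a Jordan domain. Inside $Q$, the boundary of $V$ consists of finitely many subarcs of the given barriers, with their orientations. At each point, the angle of $V$ is at most the left angle of any given barrier through that point. This proves (a).

For (b), add to $P$ the discs $\B_{r_0}(y)$ with $y\in P\cap\overline\D$. Let $W$ touch the resulting compact set at $x$. If $x$ lies in one of the discs, then $\kappa_W(x)\ge-1/r_0\ge f(x)$. Otherwise $x\notin\D$ is an inner point of a barrier that has $W$ on its left. The left angle must then equal $\pi$, and $\kappa_W(x)$ is at least the one-sided curvatures, which exceed $f(x)$.
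\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:pei}]
There are at most $C^N$ choices of a sequence of $N$ sites together with a subset of at least $N/2$ of them. Each such subset contains $cN$ sites with independent states. All of these are bad with probability at most $\eps_0^{cN}$. Sum over $N\ge n$ and take $\eps_0$ small.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:pin}]
Call $z\in\ell\Z^2$ good if $\Isl(z,\ell,3\ell)$ occurs. Let $R\ge10\ell$ and $m(x,R)<\infty$. By Lemmas~\ref{lem:evo}(a) and~\ref{lem:shel}(b), there is a chain from $\B_1(x)$ to the complement of $B_{R/2}(x)$ all of whose nearest sites are bad. After erasing loops, Lemma~\ref{lem:pei} gives the exponential bound. By the Borel--Cantelli lemma, $m(x,|x|/2)=\infty$ for all but finitely many $x\in\Z^2$. So compact sets stay bounded, and $F\le F_c$.

For large $\ell$, \eqref{eq:core} shows that with probability at least $1-\eps_0$ each of the four discs of radius $\ell/100$ around $(\pm\frac32\ell,\pm\frac32\ell)$ contains a point that is a core point for all $F\le F_1$. Join these points clockwise by short arcs of curvature $1/(100\ell)$. For $F<\min\{F_1,1/(100\ell)\}$, Lemma~\ref{lem:bar}(b) shows that $\Isl(\ell,3\ell)$ occurs. Hence $F_c>0$.

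Finally, fix $F>0$. A disc of radius $2/F$, translated at speed $F/2$ through a region where $f=F$, stays inside the evolution of the initial disc. For small $\rho$, the obstacle-free squares of side $10+10/F$ percolate, and the disc can be moved to infinity through their centres. So $F_c(\rho)\le F$. This last argument does not use (A).
\end{proof}

\end{document}
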